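\documentclass{amsart}
\usepackage{amssymb}
\def\rr{\mathbb{R}}
\def\rn{\mathbb{R}^n}
\def\sn{\mathbb{S}^{n-1}}
\def\cy{\mathcal{C}}
\def\eps{\varepsilon}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{claim}{Claim}[section]
\title[Discontinuous symmetry breaking]{Discontinuous symmetry breaking for a $p$--Laplace equation with Hardy potential and critical nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the ground states of $-\Delta_pu-\mu|x|^{-p}u^{p-1}=\sum_jc_j|x|^{-s_j}u^{p^\star(s_j)-1}$ in $\rn$ for $\mu<0$. With one nonlinear term, they are the Hardy--Sobolev extremals. For $p=2$, Dolbeault, Esteban and Loss proved that these extremals are radial exactly when the radial solution is linearly stable. We prove that this criterion remains true for $p$ slightly larger than $2$, and that it does not extend to any $p<2$. For $7/6<p<2$ it fails in every dimension and for every such sum of critical terms. The extremals then lose their symmetry by a jump, at a value of $\mu$ where a strictly stable radial extremal coexists with non--radial ones.
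\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper deals with the shape of the least energy positive solutions $u\in D_1^p(\rn)$ of
\begin{equation}\label{eq}
-\Delta_pu-\mu\frac{u^{p-1}}{|x|^p}=\sum_{j=1}^Jc_j\frac{u^{q_j-1}}{|x|^{s_j}}\quad\hbox{in }\rn,\qquad q_j:=p^\star(s_j)=\frac{p(n-s_j)}{n-p}.
\end{equation}
Here $1<p<n$, $\mu\le0$, $c_j>0$ and $p>s_1>\dots>s_J\ge0$, with $s_1>0$. The space $D_1^p(\rn)$ is the completion of $C_c^\infty(\rn)$ under $\|\nabla\cdot\|_p$. The energy and the mountain--pass level of \eqref{eq} are
$$\Phi(u):=\frac1p\int_{\rn}\Big(|\nabla u|^p-\mu\frac{|u|^p}{|x|^p}\Big)dx-\sum_j\frac{c_j}{q_j}\int_{\rn}\frac{u_+^{q_j}}{|x|^{s_j}}\,dx,\qquad c_\mu:=\inf_{u_+\not\equiv0}\max_{\kappa>0}\Phi(\kappa u).$$
Every nontrivial critical point has energy at least $c_\mu$. We call it a {\it ground state} when equality holds. For $J=1$ the ground states are, up to a factor, the non--negative extremals of the Hardy--Sobolev inequality
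\begin{equation}\label{hs}
\Big(\int_{\rn}\frac{|u|^{p^\star(s)}}{|x|^s}\,dx\Big)^{p/p^\star(s)}\le K(n,p,\mu,s)\int_{\rn}\Big(|\nabla u|^p-\mu\frac{|u|^p}{|x|^p}\Big)dx .
\end{equation}

\medskip\noindent Filippucci, Pucci and Robert \cite{fpr} solved the doubly critical equation, that is $J=2$ and $s_2=0$. They also proved that \eqref{hs} has extremals, and that these are radial for $\mu\ge0$. For $\mu>0$ and one nonlinearity, all positive solutions of finite energy are now classified \cite{afp,osv,le}. For $\mu<0$ symmetrization is not available, and symmetry can be lost.

\medskip\noindent For $p=2$ the symmetry range of \eqref{hs} is known. Catrina and Wang \cite{cw} found non--radial extremals. Felli and Schneider \cite{fs} computed the range where the radial solution is linearly unstable. Dolbeault, Esteban and Loss \cite{del} proved symmetry everywhere else, and Frank and Peteranderl \cite{fp} obtained a quartic remainder term on the threshold. These works rely on the equivalence of \eqref{hs} with a Caffarelli--Kohn--Nirenberg inequality. For $p\ne2$ the two inequalities are different, and we refer to \cite{bw,sw,flz} for the second one. We know of no earlier result which decides whether linear stability governs symmetry in \eqref{hs} when $p\neq2$.

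\medskip\noindent Up to the dilations $u\mapsto r^{(n-p)/p}u(r\,\cdot)$, equation \eqref{eq} has exactly one positive radial solution $u_\mu$ (Claim~\ref{c:rad}). We set
\begin{equation}\label{lam}
\lambda(\mu):=\inf_\psi\frac{\int_{\rn}|\nabla u_\mu|^{p-2}u_\mu^2\big((p-1)|\nabla\psi|^2+(n-1)|x|^{-2}\psi^2\big)\,dx}{\sum_jc_j(q_j-p)\int_{\rn}|x|^{-s_j}u_\mu^{q_j}\psi^2\,dx}.
\end{equation}
The infimum runs over the nonzero, locally absolutely continuous functions of $|x|\in(0,\infty)$ with finite numerator. Numerator minus denominator is $n$ times the second variation of $\Phi$ in the direction $u_\mu\psi\,x_1/|x|$. Thus $u_\mu$ is {\it linearly stable} under non--radial perturbations if $\lambda(\mu)\ge1$, and {\it strictly} so if $\lambda(\mu)>1$.

For the existence of ground states we use the condition
\begin{equation}\label{H}
s_J>0\qquad\hbox{or}\qquad s_{J-1}<\frac{n-p}{p-1}.
\end{equation}
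It is automatic when $J=1$, and also when $n\ge p^2$. Our main result is the following.

\begin{thm}\label{th1}
Let $n\ge2$ and $7/6<p<2$.\par
{\rm(i)} If $\mu\le0$ and $u_\mu$ is a ground state, then $\lambda(\mu)>1$.\par
{\rm(ii)} There is a nonempty open interval of negative $\mu$ on which $\lambda(\mu)>1$ and $u_\mu$ is not a ground state.\par
\noindent Assume in addition \eqref{H}. Then ground states exist for all $\mu\le0$, and:\par
{\rm(iii)} There is $\mu^*<0$ such that, for $\mu^*<\mu\le0$, the only ground states are the dilations of $u_\mu$. For $\mu=\mu^*$, both $u_{\mu^*}$ and a non--radial solution are ground states.\par
{\rm(iv)} If $\mu_k\le0$ and $\mu_k\to\mu$, then any non--radial ground states for $\mu_k$ converge in $D_1^p(\rn)$, up to dilations and a subsequence, to a non--radial ground state for $\mu$.\par
\noindent All these statements also hold for each $p\in(1,7/6]$ when $n=3$, $J=1$ and $s_1$ is small enough.
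\end{thm}

On the other side of $p=2$, the criterion of \cite{del} survives.

\begin{thm}\label{th2}
Let $n\ge3$ and $s\in(0,2)$. There is $p_0>2$ such that the following holds for $2\le p<p_0$ and all $\mu\le0$. If $\lambda(\mu)<1$, no extremal of \eqref{hs} is radial. If $\lambda(\mu)\ge1$, the non--negative extremals are the multiples of the dilations of $u_\mu$. In that case, with $q:=p^\star(s)$,
$$K(n,p,\mu,s)^{-\frac q{q-p}}=\frac{q\,|\sn|}{q-p}\int_\rr\Big[\frac qp\Big((n-p)m-(p-1)|m|^{\frac p{p-1}}-\mu\Big)\Big]_+^{\frac p{q-p}}dm .$$
\end{thm}

\medskip\noindent Both theorems come from one feature of the case $\mu<0$: the gradient of $u_\mu$ vanishes on a whole sphere. For $3/2<p<5/2$, an angular perturbation of size $\eps$ dominates this gradient in a layer of width $\eps^{p-1}$. The layer adds to the energy a term of order $\eps^{2p-1}$, with the sign of $p-2$. The second variation does not see this term, and it is larger than the quartic term which decides the matter for $p=2$. For $p\le3/2$ the weight $|\nabla u_\mu|^{p-2}$ is not integrable, a threshold familiar from \cite{ds}. The layer then gives a smaller gain, which still beats $\eps^4$ when $p>7/6$.

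\medskip\noindent Symmetry breaking in a linearly stable regime was found in \cite{dett} for other interpolation inequalities, with $p=2$, by a comparison of best constants. Local minimality of one--dimensional solutions of a quasilinear problem was studied in \cite{naz}. Theorem~\ref{th2} is perturbative: it builds on \cite{del,fp}, and $p_0$ is not explicit. We leave open the larger values of $p$, and the remaining cases with $p\le7/6$. We also do not prove that symmetry fails for every $\mu<\mu^*$.

\medskip\noindent Section~\ref{s:pre} describes the radial solution. Section~\ref{s:layer} contains the layer estimate, from which Theorem~\ref{th1} for $p>7/6$ is deduced in Section~\ref{s:th1}. Theorem~\ref{th2} is proved in Section~\ref{s:th2}. The Appendix treats $p\le7/6$.

\section{Preliminaries and the radial solution}\label{s:pre}

We put $\Lambda:=-\mu\ge0$, $a:=(n-p)/p$ and $p':=p/(p-1)$. We write $u(x)=|x|^{-a}v(t,\theta)$, where $t=\ln|x|$ and $\theta=x/|x|$. This identifies $D_1^p(\rn)$ with $W^{1,p}(\cy)$, where $\cy:=\rr\times\sn$, and it turns dilations into translations in $t$. Let
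$$Dv:=(\partial_tv-av,\nabla_\theta v),\qquad F(v):=\sum_j\frac{c_j}{q_j}v_+^{q_j},\qquad f:=F'.$$
Hardy's inequality reads $a\|v\|_p\le\|Dv\|_p$, and
$$\Phi(v)=\frac1p\|v\|^p-\int_\cy F(v),\qquad\|v\|^p:=\int_\cy\big(|Dv|^p+\Lambda|v|^p\big).$$
Nontrivial critical points are positive and of class $C^1$, as in \cite[Claim~4.3]{fpr}. The letters $c,C$ denote positive constants which may change from line to line.

Define $g(v):=f(v)/v^{p-1}$, $G(v):=pF(v)/v^p$ and
$$h(m):=\Lambda+pam-(p-1)|m|^{p'} .$$
The function $h$ is strictly concave. It is positive exactly on an interval $(m_-,m_+)$, where $m_-<0$ if $\Lambda>0$ and $m_-=0$ if $\Lambda=0$.

\begin{claim}\label{c:rad}
There is a unique positive radial solution $U\in W^{1,p}(\cy)$ with its maximum at $t=0$. Set
$$\rho:=U^p,\qquad\sigma:=a-U'/U,\qquad m:=|\sigma|^{p-2}\sigma .$$
Then $m$ increases from $m_-$ to $m_+$, and
\begin{equation}\label{ode}
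h(m)=G(U),\qquad m'=g(U)-G(U)>0,\qquad \Phi(U)=\frac{|\sn|}p\int_{m_-}^{m_+}\rho\,dm .
\end{equation}
\end{claim}

\noindent{\it Proof of Claim~\ref{c:rad}:} For a positive radial function the equation is $m'+h(m)=g(U)$. Since $h'(m)=p(a-\sigma)=\rho'/\rho$, the function $\rho h(m)-pF(U)$ is constant. It is integrable, so it is zero. This gives the first two identities. The third one follows from $p\Phi(U)=\int_\cy\rho\,(g-G)(U)$.

The function $G$ is an increasing diffeomorphism of $(0,\infty)$. Hence $m$ solves the autonomous equation $m'=(g-G)(G^{-1}(h(m)))$, with $m(0)=a^{p-1}$. On $(m_-,m_+)$ the right hand side is $C^1$, positive and at most $Ch(m)$. So the solution is unique and global, and it joins $m_-$ to $m_+$. Conversely, since $vG'(v)=p(g-G)(v)$, the function $U:=G^{-1}(h(m))$ satisfies $U'/U=a-\sigma$. It therefore solves the equation and decays exponentially.\hfill$\Box$

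\medskip\noindent This proof does not use $s_1>0$. It shows that $U$ and $m$ depend continuously on $(p,s_j,\Lambda)$ in $C^1_{\rm loc}$. It also gives $|\sigma|\le C$ and $ce^{-C|t|}\le U\le Ce^{-c|t|}$, locally uniformly in these parameters. When $\Lambda>0$, we denote by $t_0<0$ the zero of $m$. It is simple, and $\{t=t_0\}$ is the critical sphere of $u_\mu$. From \eqref{ode} we get
\begin{equation}\label{rm}
(\rho m)'=\rho\,\big(g(U)-\Lambda-|\sigma|^p\big).
\end{equation}

\begin{claim}\label{c:large}
The levels $c_\mu$ and $\Phi(U)$ are continuous in $\Lambda$, and $c_\mu<\Phi(U)$ for $\Lambda$ large.
\end{claim}

\noindent{\it Proof of Claim~\ref{c:large}:} Changing $\Lambda$ into $\Lambda'$ multiplies $\|v\|^p$ by at most $\tau:=1+a^{-p}|\Lambda-\Lambda'|$. It then multiplies $\max_\kappa\Phi(\kappa v)$ by at most $\tau^{q_1/(q_1-p)}$. Together with \eqref{ode}, this gives the continuity.

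Let $q:=q_J$ and let $\Lambda$ be large. A bump function of radius $\Lambda^{-1/p}$ gives $c_\mu\le C\Lambda^{q/(q-p)-n/p}$. For $0<m<c\Lambda^{1/p'}$ we have $h(m)\ge\Lambda/2$, and so $\rho\ge c\Lambda^{p/(q-p)}$. By \eqref{ode}, $\Phi(U)\ge c\Lambda^{q/(q-p)-1/p}$. Since $n\geq2$, the claim follows.\hfill$\Box$

\medskip\noindent We turn to the second variation. Let $W:=\sum_jc_j(q_j-p)U^{q_j-p}$ and
$$E(\psi):=\int_\rr\rho|\sigma|^{p-2}\big((p-1)\psi'^2+(n-1)\psi^2\big),\qquad I(\psi):=\int_\rr\rho W\psi^2 .$$
Then \eqref{lam} reads $\lambda=\inf E/I$. For $w=U\omega$, an integration by parts based on \eqref{rm} gives
\begin{equation}\label{Q}
\begin{aligned}
\mathcal Q(w)&:=\int_\cy|DU|^{p-2}\big((p-1)(\partial_tw-aw)^2+|\nabla_\theta w|^2\big)+\big((p-1)\Lambda U^{p-2}-f'(U)\big)w^2\\
&=\int_\cy\rho|\sigma|^{p-2}\big((p-1)(\partial_t\omega)^2+|\nabla_\theta\omega|^2\big)-\rho W\omega^2 .
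\end{aligned}
\end{equation}
If $\omega$ has zero mean on each sphere, the Poincar\'e inequality on $\sn$ yields
\begin{equation}\label{Qlow}
\mathcal Q(U\omega)\ge(\lambda-1)\int_\cy\rho W\omega^2 .
\end{equation}

\begin{claim}\label{c:eig}
The infimum $\lambda$ is achieved by a bounded function $\psi\ge0$. Where $\sigma\ne0$, the flux $P:=(p-1)\rho|\sigma|^{p-2}\psi'$ satisfies
\begin{equation}\label{flux}
P'=\rho\,\big((n-1)|\sigma|^{p-2}-\lambda W\big)\psi .
\end{equation}
If $p>3/2$, then $P$ is locally absolutely continuous on $\rr$. If $\Lambda>0$, then $\psi'$ is bounded away from $t_0$.
\end{claim}

\noindent{\it Proof of Claim~\ref{c:eig}:} We have $|\sigma|^{2-p}\in L^1_{\rm loc}$, and $W|\sigma|^{2-p}\to0$ at $\pm\infty$. When $\Lambda=0$, the limit at $-\infty$ follows from $W\le Ch(m)\le C\sigma^{p-1}$. So the sets $\{E\le C\}$ are locally equicontinuous, and the tails of $I$ are uniformly small on them. Hence a minimizer $\psi\ge0$ exists, and it solves \eqref{flux}. For $p>3/2$ the weight $|\sigma|^{p-2}$ is locally integrable, and the equation holds weakly on $\rr$.

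Choose $T$ such that $(n-1)|\sigma|^{p-2}>\lambda W$ for $|t|\ge T$. If $\psi>\psi(T)$ somewhere on $(T,\infty)$, then replacing $\psi$ by $\min\{\psi,\psi(T)\}$ on this interval makes $E-\lambda I$ negative. The same applies at $-T$. Thus
\begin{equation}\label{sup}
\sup_\rr\psi=\max_{[-T,T]}\psi .
\end{equation}
If $\Lambda>0$, the equation for $\psi$ has bounded coefficients away from $t_0$, which bounds $\psi'$.\hfill$\Box$

\medskip\noindent Let $\mathcal L\zeta:=-(p-1)(\rho|\sigma|^{p-2}\zeta')'+\rho((n-1)|\sigma|^{p-2}-W)\zeta$. We have $(p-1)|\sigma|^{p-2}\sigma'=m'$ and $m''=(a-\sigma)(W-pm')$. Together with $a(q_j-p)=p-s_j$, these identities give
\begin{equation}\label{sols}
\begin{aligned}
\mathcal L(a-\sigma)&=(n-1)\rho|\sigma|^{p-2}(a-\sigma),\\
\mathcal L(\sigma e^{-t})&=\rho e^{-t}\Big(\sum_jc_js_jU^{q_j-p}-p\Lambda\Big).
\end{aligned}
\end{equation}
Let $\zeta$ be one of these two functions. If $E(\psi)<\infty$ and $\zeta>0$ on the support of $\psi$, then Picone's identity, a cut--off at infinity and Fatou's lemma yield
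\begin{equation}\label{pic}
E(\psi)-I(\psi)\ge(p-1)\int_\rr\rho|\sigma|^{p-2}\zeta^2\big((\psi/\zeta)'\big)^2+\int_\rr\frac{\mathcal L\zeta}\zeta\,\psi^2,
\end{equation}
provided $\mathcal L\zeta\geq0$ there. Taking $\zeta=\sigma e^{-t}$ and $\psi$ a minimizer, we obtain
\begin{equation}\label{lam0}
\lambda>1\quad\hbox{when }\Lambda=0 .
\end{equation}

We end this section with a formula for the energy near $U$. For $\omega$ bounded and Lipschitz on $\cy$, let
$$B:=\big((\sigma-\partial_t\omega)^2+|\nabla_\theta\omega|^2\big)^{p/2}-|\sigma|^p+pm\,\partial_t\omega\ge0,\qquad A(\omega):=\frac1p\int_\cy\rho e^{p\omega}B .$$
We write $z:=\theta_1$ and $N:=\int_{\sn}z^2$, so that $\int_{\sn}|\nabla z|^2=(n-1)N$.

\begin{claim}\label{c:exp}
Let $\varphi=\varphi_\eps(t)$ be Lipschitz, with $\|\varphi\|_\infty=O(\eps)$ and $A(z\varphi)=O(\eps^2)$ as $\eps\to0$. Then
$$c_\mu-\Phi(U)\le A(z\varphi)-\frac N2I(\varphi)+O(\eps^4).$$
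\end{claim}

\noindent{\it Proof of Claim~\ref{c:exp}:} Let $\omega:=z\varphi$. By \eqref{rm}, $\|Ue^\omega\|^p=\int_\cy\rho e^{p\omega}(B+g(U))$. Put $H_j(y):=(e^{q_jy}-1)/q_j-(e^{py}-1)/p$. Then
$$\phi(\tau):=\Phi(Ue^{\omega+\tau})-\Phi(U)=e^{p\tau}A(\omega)-\sum_jc_j\int_\cy U^{q_j}H_j(\omega+\tau).$$
We have $H_j(0)=H_j'(0)=0$ and $H_j''(0)=q_j-p$. Since $\omega$ is odd in $\theta$, it follows that $\phi(0)=A(\omega)-\frac N2I(\varphi)+O(\eps^4)$ and $\phi'(0)=O(\eps^2)$. Moreover $\phi''\le-c$ near $0$. The only critical point of $\phi$ is its maximum, so $\max\phi=\phi(0)+O(\eps^4)$.\hfill$\Box$

\section{The effect of the critical sphere when $p<2$}\label{s:layer}

\begin{prop}\label{p:layer}
Let $7/6<p<2$ and $\Lambda>0$. If $\lambda\le1$, then $c_\mu<\Phi(U)$.
\end{prop}

\noindent The point is that $\lambda=1$ is allowed. We first prove two claims, valid for all $1<p<2$. Let $d(t):=\min\{1,|t-t_0|\}$ and $\alpha:=(2-p)/(p-1)>0$. By Claim~\ref{c:rad},
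$$|\sigma|\asymp d^{1+\alpha}\quad\hbox{and}\quad|\sigma|^{p-2}\asymp d^{-\alpha}\quad\hbox{on }\rr .$$
Note that $(p-1)(1+\alpha)=1$ and $(p-1)(1-\alpha)=2p-3$. Let $\psi$ and $P$ be as in Claim~\ref{c:eig}.

\begin{claim}\label{c:psi}
We have $|\psi'|\le Cd^\alpha$. If $p>3/2$, then $\psi(t_0)>0$. If $p\le3/2$, then $\psi\le Cd^{1+\alpha}$, the limits $P(t_0^\pm)$ exist, and $[P]:=P(t_0^+)-P(t_0^-)>0$.
\end{claim}

\noindent{\it Proof of Claim~\ref{c:psi}:} Let $p>3/2$. Then $P$ is continuous, which gives the bound on $\psi'$. If $\psi(t_0)=0$, then $P(t_0)=0$ because $\psi\ge0$. The pair $(\psi,P)$ solves a linear system with locally integrable coefficients, so $\psi\equiv0$. This is impossible.

Let $p\le3/2$, that is $\alpha\ge1$. Since $E(\psi)<\infty$, we have $\psi(t_0)=0$. Suppose that $\psi\le Cd^b$ with $0\le b\le\alpha-1$. Then \eqref{flux} gives $|P|\le Cd^{b-\alpha+1/2}$ near $t_0$, and hence $\psi\le Cd^{b+3/2}$. After finitely many steps $P'$ is integrable. So $P(t_0^\pm)$ exist, and the two bounds follow.

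Since $\psi\ge0$, we have $P(t_0^+)\ge0\ge P(t_0^-)$. If $P(t_0^+)=0$, then integrating twice gives $|P(t)|\le C(t-t_0)^2\sup_{(t_0,t)}|P|$ for $t>t_0$ close to $t_0$. Hence $\psi\equiv0$ on $(t_0,\infty)$. The same holds on the left, and therefore $[P]>0$.\hfill$\Box$

\medskip\noindent Fix $\chi\in C_c^\infty(\rr)$ with $0\le\chi\le1$ and $\chi=1$ near $t_0$.

\begin{claim}\label{c:A}
Let $\varphi:=\eps\psi+\beta\chi$, with $0\le\beta\le\eps$. Let $2\le\ell<\min\{4,p'+1\}$ and $L\in(0,1)$. If $\eps/L$ is small enough, then
$$\begin{aligned}
A(z\varphi)\le{}&\frac N2\int_\rr\rho|\sigma|^{p-2}\Big((p-1)\varphi'^2+(n-1){\bf1}_{\{d>L\}}\varphi^2\Big)\\
&+C\Big(\eps^\ell+L\sup_{\{d\le L\}}\varphi^p+\eps^2\int_{\{d>L\}}\rho\,d^{-\alpha-2}\varphi^2\Big),
\end{aligned}$$
where $C$ does not depend on $\eps$, $\beta$ and $L$.
\end{claim}

\noindent{\it Proof of Claim~\ref{c:A}:} Let $\omega:=z\varphi$, $X:=\partial_t\omega/\sigma$ and $\eta:=\varphi|\nabla z|$. By Claim~\ref{c:psi}, $|X|+|\omega|\le C\eps/d$. We split $B=|\sigma|^pb(X)+B_2$, where $b(X):=|1-X|^p-1+pX$. Since $y\mapsto y^{p/2}$ is concave,
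\begin{equation}\label{conc}
B_2\le\min\Big\{\eta^p,\ \frac p2|\sigma|^{p-2}|1-X|^{p-2}\eta^2\Big\}.
\end{equation}
The map $\theta\mapsto-\theta$ changes the signs of $X$ and $\omega$, and preserves $\eta$. We average the integrand over this map.

For the first part,
$$\frac12\sum_\pm e^{\pm p\omega}b(\pm X)\le\frac{p(p-1)}2X^2+C(\eps/d)^\ell .$$
This is Taylor's formula when $\eps/d$ is small, and it follows from $b(X)\le CX^2$ otherwise. Moreover $\rho|\sigma|^pd^{-\ell}$ is integrable, because $|\sigma|^p\asymp d^{p'}$.

For $B_2$, we use the first bound in \eqref{conc} on $\{d\le L\}$. On $\{d>L\}$ we use the second one, together with $\frac12\sum_\pm e^{\pm p\omega}|1\mp X|^{p-2}\le1+C\eps^2d^{-2}$. Integration over $\cy$ gives the claim.\hfill$\Box$

\medskip\noindent{\bf Proof of Proposition~\ref{p:layer}:} We combine Claims~\ref{c:exp} and~\ref{c:A}, and use $I\ge\lambda I$ and $E(\psi)=\lambda I(\psi)$. In both cases below, the estimates also show that $A(z\varphi)=O(\eps^2)$.

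\smallskip\noindent{\it Case 1:} $3/2<p<2$. Take $\beta=0$, $\ell=3$ and $L=\delta\eps^{p-1}$, with $\delta\in(0,1)$ fixed. Since $\psi(t_0)>0$, the part of $E(\varphi)$ which is missing in Claim~\ref{c:A} is
$$(n-1)\eps^2\int_{\{d\le L\}}\rho|\sigma|^{p-2}\psi^2\ge c\,\eps^2L^{1-\alpha}=c\,\delta^{1-\alpha}\eps^{2p-1}.$$
The last two error terms are at most $C\delta\eps^{2p-1}$ and $C\eps^4L^{-1-\alpha}=C_\delta\eps^3$. Hence
$$c_\mu-\Phi(U)\le-\big(c\,\delta^{1-\alpha}-C\delta\big)\eps^{2p-1}+C_\delta\,\eps^3 .$$
We choose $\delta$ so small that the bracket is positive. Since $2p-1<3$, the right hand side is negative for $\eps$ small.

\smallskip\noindent{\it Case 2:} $7/6<p\le3/2$. Because $p>7/6$, we can pick $\gamma$ with
$$\frac1{2(p-1)}<\gamma<\min\Big\{3,\frac1{p-1}\Big\}.$$
Take $\beta=\eps^\gamma$, $L=\beta^{p-1}$ and $\ell\in(1+\gamma,4)$. This is admissible, since $\gamma>1$, $\eps/L\to0$ and $p'\ge3$.

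By Claim~\ref{c:psi}, $\varphi\le C\beta$ on $\{d\le L\}$. Also $\beta^2\int_{\{d>L\}}\rho\,d^{-\alpha}\le C\beta^{2p-1}|\ln\eps|$. So the terms quadratic in $\beta$ and all the errors are $O(\eps^\ell+\beta^{2p-1}|\ln\eps|)$. By the choice of $\gamma$ and $\ell$, this is $o(\eps\beta)$. By \eqref{flux}, the bilinear form of $E-\lambda I$ at $(\psi,\chi)$ equals $\int_{\rr\setminus\{t_0\}}(P\chi)'=-[P]$. Therefore
$$c_\mu-\Phi(U)\le-N[P]\,\eps\beta+o(\eps\beta),$$
which is negative for $\eps$ small.\hfill$\Box$

\section{Proof of Theorem~\ref{th1} in the case $p>7/6$}\label{s:th1}

The three claims of this section hold for any fixed $p\in(1,2)$. An index $k$ marks the objects attached to the $k$--th value of the parameters.

\begin{claim}\label{c:lsc}
Let $\Lambda_k\to\Lambda$, with $(\lambda_k)$ bounded. Let $\psi_k\ge0$ be minimizers with $I_k(\psi_k)=1$. Then $(\psi_k)$ is bounded in $L^\infty$. A subsequence converges locally uniformly to some $\psi$ with $I(\psi)=1$ and $E(\psi)\le\liminf\lambda_k$. In particular, $\lambda$ is lower semicontinuous. The same holds if the exponents $s_j$ also vary and converge in $[0,p)$.
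\end{claim}

\noindent{\it Proof of Claim~\ref{c:lsc}:} Since $p<2$, we have $|\sigma_k|^{p-2}\ge c$, and so $\int\rho_k(\psi_k'^2+\psi_k^2)\le C$. This gives local uniform convergence, and \eqref{sup} gives the uniform bound. As $W_k\le Ce^{-c|t|}$, we get $I(\psi)=1$. The bound on $E(\psi)$ is weak lower semicontinuity on compact subsets of $\{\sigma\ne0\}$.\hfill$\Box$

\begin{claim}\label{c:comp}
Assume \eqref{H} or $\Lambda=0$. Then a ground state exists. Let $v_k$ be ground states for $\Lambda_k\to\Lambda$. Up to translations and a subsequence, they converge to a ground state in $W^{1,p}(\cy)\cap W^{1,\infty}(\cy)$. Moreover, with $M_k(t):=\max_\theta v_k(t,\theta)$,
\begin{equation}\label{har}
cM_k\le v_k\quad\hbox{and}\quad|Dv_k|\le CM_k\quad\hbox{on }\cy .
\end{equation}
\end{claim}

\noindent{\it Proof of Claim~\ref{c:comp}:} If $s_J=0$, let $c_\infty:=\frac1nc_J^{1-n/p}K(n,p,0,0)^{-n/p}$. As in \cite[Section~7]{fpr}, we test with a Sobolev extremal centered at a distant point $y$. Its Hardy integral is $O(|y|^{-b})$ for every $b<\min\{p,(n-p)/(p-1)\}$. The term of index $J-1$ is at least $c|y|^{-s_{J-1}}$. So our assumption gives $c_\mu<c_\infty$.

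Let $(v_k)$ be a Palais--Smale sequence at level $c_\mu$. One exists by \cite{ar}. By Claim~\ref{c:large}, the ground states of the statement form one too. Such a sequence is bounded. Suppose that its $L^p$ norms on $(t,t+1)\times\sn$ tend to zero uniformly in $t$. Then the terms with $s_j>0$ vanish in the limit, by Lions's lemma \cite{lions}. Since $c_\mu>0$, this forces $s_J=0$, and Sobolev's inequality gives $c_\mu\ge c_\infty$. This is a contradiction.

So, after translations, $v_k\rightharpoonup v\ne0$, and $v$ is a solution (see \cite[Claim~4.3]{fpr}). By Fatou's lemma,
$$c_\mu\le\Phi(v)=\sum_jc_j\Big(\frac1p-\frac1{q_j}\Big)\int_\cy v^{q_j}\le\lim_k\sum_jc_j\Big(\frac1p-\frac1{q_j}\Big)\int_\cy(v_k)_+^{q_j}=c_\mu .$$
Hence $v$ is a ground state and $\|v_k\|\to\|v\|$. By uniform convexity, the convergence is strong.

Now let the $v_k$ be solutions. The potentials $g(v_k)$ are equi--integrable in $L^{n/p}$ on unit pieces of $\cy$. Moser's iteration \cite{gv,serrin} then bounds $v_k$ uniformly. Thus $|\Delta_pu_k|\le C|x|^{-p}u_k^{p-1}$. Harnack's inequality \cite{serrin} and the $C^{1,\gamma}$ estimates \cite{tolk}, applied on annuli, give \eqref{har} and uniform $C^{1,\gamma}$ bounds. Convergence in $W^{1,\infty}$ follows by interpolation.\hfill$\Box$

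\medskip\noindent The next claim adapts to the singular operator an argument which is classical for $p=2$, see \cite{sw,delt}.

\begin{claim}\label{c:rig}
In Claim~\ref{c:comp}, assume that the $v_k$ are non--radial and converge to $U$. Then $\lambda\le1$.
\end{claim}

\noindent{\it Proof of Claim~\ref{c:rig}:} Let $\tilde v_k\ne v_k$ be a rotation of $v_k$, and let $w_k$ be a positive multiple of $v_k-\tilde v_k$. Then $w_k$ has zero mean on each sphere. We subtract the two equations and test with $w_k$:
\begin{equation}\label{diff}
\int_\cy\langle\mathbf A_kDw_k,Dw_k\rangle+\Lambda_k\int_\cy b_kw_k^2=\int_\cy f_kw_k^2 .
\end{equation}
Here $\mathbf A_k$ is the mean of the differential of $\xi\mapsto|\xi|^{p-2}\xi$ on the segment $[D\tilde v_k,Dv_k]$, and the first integrand is zero where $Dw_k=0$. Likewise $b_k$ and $f_k$ are the means of $(p-1)v^{p-2}$ and $f'(v)$ between $\tilde v_k$ and $v_k$. We normalize $w_k$ so that both sides of \eqref{diff} equal $1$.

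By \eqref{har} and since $p<2$, we have $\mathbf A_k\ge cM_k^{p-2}$ and $f_k\le CM_k^{q_1-p}M_k^{p-2}$. The Poincar\'e inequality on $\sn$ then yields
$$\int_\cy M_k^{p-2}\big(|\nabla w_k|^2+w_k^2\big)\le C .$$
So $w_k\rightharpoonup w$ in $H^1_{\rm loc}$ along a subsequence, and $\int_\cy U^{p-2}(|\nabla w|^2+w^2)<\infty$. Since $M_k\to U$ uniformly, the right hand side of \eqref{diff} has uniformly small tails. Hence $\int_\cy f'(U)w^2=1$.

On compact subsets of $\{\sigma\ne0\}$, the coefficients $\mathbf A_k$ and $b_k$ converge uniformly. Lower semicontinuity gives $\mathcal Q(w)\le0$. The integrability of $w$ justifies \eqref{Q}, and \eqref{Qlow} shows that $\lambda\le1$.\hfill$\Box$

\medskip\noindent{\bf Proof of Theorem~\ref{th1} when $p>7/6$:} Point (i) follows from \eqref{lam0} and Proposition~\ref{p:layer}. The rest of the proof uses only (i) and $1<p<2$.

Let $\mathcal R$ be the set of $\Lambda\ge0$ for which $U$ is a ground state. Let $\mathcal N$ be the set of $\Lambda\ge0$ for which some ground state is non--radial.

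Let $\Lambda=0$, let $u$ be a ground state, and let $u_*$ be its Schwarz symmetrization. If $u\ne u_*$, then $\Phi(\kappa u_*)<\Phi(\kappa u)$ for all $\kappa>0$, by the P\'olya--Szeg\H o inequality and \cite[Theorem~3.4]{ll}. This contradicts the definition of $c_\mu$. Hence $0\in\mathcal R\setminus\mathcal N$.

By Claim~\ref{c:large}, $\mathcal R$ is compact. By (i) and Claim~\ref{c:lsc}, we have $\lambda>1$ on an interval to the right of $\max\mathcal R$. This is (ii).

Assume \eqref{H}. By Claim~\ref{c:comp}, a sequence as in (iv) converges to a ground state. If the limit were radial, then (i) and Claim~\ref{c:rig} would contradict each other. This proves (iv), and shows that $\mathcal N$ is closed. Since $\mathcal R\cup\mathcal N=[0,\infty)$, the number $\Lambda^*:=\min\mathcal N$ exists and is positive. As $\mathcal R$ is closed, $[0,\Lambda^*]\subset\mathcal R$. So (iii) holds with $\mu^*:=-\Lambda^*$.\hfill$\Box$

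\section{A symmetry result for $p>2$}\label{s:th2}

In this section $J=1$, $c_1=1$ and $q=p^\star(s)$. We use the following facts about $p=2$.

\begin{thm}[\cite{fs}, \cite{del}, \cite{fp}]\label{known}
Let $p=2$ and $\Lambda_{FS}:=4(n-1)/(q^2-4)-a^2>0$. Then $\lambda\ge1$ if and only if $\Lambda\le\Lambda_{FS}$. In this range:\par
{\rm(a)} The kernel $\mathcal K$ of $\Phi''(U)$ is $\rr U'$ if $\Lambda<\Lambda_{FS}$. If $\Lambda=\Lambda_{FS}$, then $\lambda=1$, and $\mathcal K$ is spanned by $U'$ and the functions $U^{q/2}\theta_i$. The form $\Phi''(U)$ is coercive on the functions of $H^1(\cy)$ which are $L^2$--orthogonal to $Z:=U^{q-2}(\rr U\oplus\mathcal K)$.\par
{\rm(b)} Every positive solution in $L^q(\cy)$ is a translate of $U$.\par
{\rm(c)} If $\Lambda=\Lambda_{FS}$, then $\|v\|^2-K(n,2,\mu,s)^{-1}\|v\|_q^2\ge c\,{\rm dist}(v,\mathcal M)^4/\|v\|^2$ on $H^1(\cy)$, where $\mathcal M$ is the set of multiples of translates of $U$.
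\end{thm}

\noindent The main step towards Theorem~\ref{th2} is the following.

\begin{prop}\label{p:sym}
Let $p_k>2$ and $p_k\to2$. Let $\Lambda_k\ge0$ be such that $\lambda_k\ge1$, and let $v_k$ be ground states. Then $v_k$ is radial for $k$ large.
\end{prop}

\noindent We pass to subsequences freely, and assume $p_k\le9/4$. The index $\infty$ refers to the limit problem, for which $p=2$. We often drop the index $k$ from $p$, $q$ and $a$.

\begin{claim}\label{c:conv}
We have $\Lambda_k\to\Lambda_\infty\le\Lambda_{FS}$ and $\limsup\lambda_k\le\lambda_\infty$. After translations, $v_k\to U_\infty$ uniformly on $\cy$.
\end{claim}

\noindent{\it Proof of Claim~\ref{c:conv}:} We take $\psi=1$ in $E_k\ge I_k$ and use \eqref{rm}. This gives
$$(q-p)\int_\rr\rho_k(|\sigma_k|^p+\Lambda_k)\le(n-1)\int_\rr\rho_k|\sigma_k|^{p-2}.$$
By Young's inequality, $(\Lambda_k)$ is bounded. Fixed test functions give $\limsup\lambda_k\le\lambda_\infty$, and so $\Lambda_\infty\le\Lambda_{FS}$.

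We have $\|v_k\|^p=\int_\cy v_k^q\le\int_\cy U_k^q\le C$, and $q$ is uniformly below the Sobolev exponent. Hence $(v_k)$ is bounded in a H\"older space \cite{serrin}. Hardy's inequality gives $\max v_k^{q-p}\ge a^p$. We translate a maximum point to $t=0$. Then $v_k\to v\ne0$ locally uniformly and weakly in $H^1_{\rm loc}$.

Since $\big||\xi|^{p-2}\xi-\xi\big|\le C(p-2)(1+|\xi|^2)$, the function $v$ solves the limit equation. By Theorem~\ref{known}(b), $v=U_\infty$. As $\limsup\int_\cy v_k^{q}\le\int_\cy U_\infty^{q_\infty}$, no mass escapes to infinity. By equicontinuity, the convergence is uniform.\hfill$\Box$

\medskip\noindent We compare $v_k$ with a function $Y_k$. If $\Lambda_\infty<\Lambda_{FS}$, we simply take $Y_k:=U_k$. If $\Lambda_\infty=\Lambda_{FS}$, then $\lambda_k\to1$, and $Y_k$ has to follow the neutral directions. We build it in two steps.

\medskip\noindent{\it Step 1: the eigenfunction.} The linear system satisfied by $(\psi_k,P_k)$ has coefficients converging in $L^1_{\rm loc}$. After normalization, $(\psi_k,P_k)$ converges locally uniformly to a nontrivial solution of the limit system. By \eqref{sup}, $(\psi_k)$ is bounded in $L^\infty$. So the Wronskian of its limit with $\psi_\infty:=U_\infty^{q_\infty/2-1}$ vanishes, and we may assume that $\psi_k\to\psi_\infty$.

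Fix a cut--off function $\chi$ equal to $1$ near $t_{0,\infty}$. We write $\psi_k=\sigma_kb_k+\bar\psi_k$, where
$$b_k:=\chi\,\frac{\psi_k-\psi_k(t_{0,k})}{\sigma_k},\qquad\bar\psi_k:=\chi\,\psi_k(t_{0,k})+(1-\chi)\psi_k .$$
Both functions are bounded in $W^{1,\infty}(\rr)$. Indeed $\psi_k'=\Theta_k\sigma_k'$, where $\Theta_k:=P_k/(\rho_km_k')$ is locally Lipschitz, uniformly in $k$. So near $t_{0,k}$ we have
$$b_k'=\frac{\sigma_k'}{\sigma_k^2}\int_{t_{0,k}}^t\Theta_k'\sigma_k ,$$
which is bounded because $|\sigma_k'/\sigma_k|\le C/|t-t_{0,k}|$. The functions $b_k$, $\bar\psi_k$ and their derivatives converge a.e. to their smooth counterparts for $p=2$.

\medskip\noindent{\it Step 2: the comparison function.} Let $\xi(t,z)$ be smooth, compactly supported, even in $z$, and independent of $t$ near $t_{0,\infty}$. It will be chosen in Claim~\ref{c:app}. Let $y=\eps e\in\rn$ be small, with $\eps\ge0$ and $|e|=1$. From now on $z:=e\cdot\theta$. Set
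$$T(t,\theta):=(t+\eps zb_k(t),\theta),\qquad\Omega:=\eps z\bar\psi_k(t)+\eps^2\xi(t,z),$$
and define $Y=Y_{k,y}$ by
$$Y\circ T:=U_k\exp(\Omega+a\eps zb_k).$$
The chain rule gives $(DY/Y)\circ T=X=(X_1,X_2)$, where
\begin{equation}\label{X}
X_1=-\sigma_kM,\qquad M:=\frac{1-\partial_t\Omega/\sigma_k}{1+\eps zb_k'},\qquad X_2=\nabla_\theta\Omega-\eps b_kX_1\nabla z .
\end{equation}
Recall that $\partial_t\Omega=0$ near $t_{0,\infty}$. So $M$ and $X_2$ are holomorphic in $\eps$ on a fixed disc, and bounded there uniformly in $k$, $t$ and $\theta$. Moreover $M=1+O(\eps)$ and $X_2=\eps\psi_k\nabla z+O(\eps^2)$.

Since $p\le9/4$, we have $DU_k\in W^{1,p}$. Composition with $T^{-1}$ is strongly continuous on $L^p$, and it is differentiable in $\eps$ on functions of $W^{1,p}$. Hence, for fixed $k$,
\begin{equation}\label{first}
Y=U_k+\eps zU_k\psi_k+o(\eps)\quad\hbox{in }W^{1,p}(\cy).
\end{equation}

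\medskip\noindent In the next two claims $y_k\to0$ is arbitrary, $\eps_k:=|y_k|$, and $Y_k:=Y_{k,y_k}$ when $\Lambda_\infty=\Lambda_{FS}$. In both cases we set
$$\|r\|_k^2:=\int_\cy|DY_k|^{p-2}|Dr|^2+\Lambda_k\int_\cy Y_k^{p-2}r^2 .$$

\begin{claim}\label{c:coer}
There is $\delta>0$, depending only on the limit problem, with the following property. Let $r_k\in W^{1,p_k}(\cy)$ be orthogonal to $Z$, with $\|r_k\|_\infty\to0$. Then, for $k$ large,
$$\Phi_k(Y_k+r_k)\ge\Phi_k(Y_k)+\Phi_k'(Y_k)r_k+\frac\delta2\|r_k\|_k^2 .$$
\end{claim}

\noindent{\it Proof of Claim~\ref{c:coer}:} By Theorem~\ref{known}(a), there is $\delta>0$ such that, in the limit problem,
\begin{equation}\label{gap}
(1-2\delta)\|r\|^2>(1+\delta)(q_\infty-1)\int_\cy U_\infty^{q_\infty-2}r^2\quad\hbox{for }0\ne r\perp Z .
\end{equation}
For $p\ge2$ and vectors $\eta,\zeta$, we have
$$|\eta+\zeta|^p-|\eta|^p-p|\eta|^{p-2}\eta\cdot\zeta\ge\max\Big\{\frac p2|\eta|^{p-2}|\zeta|^2,\ \frac{|\zeta|^p}{2^{p-1}-1}\Big\}.$$
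The first bound is the convexity of $y\mapsto y^{p/2}$, and the second one is in \cite{lind}. The Taylor remainder of $F$ is at most $(1+\delta)\frac{q-1}2Y_k^{q-2}r_k^2+C_\delta|r_k|^q$. By Hardy's inequality, $\int|r_k|^q=o(\int|Dr_k|^p)$. So it is enough to prove that
\begin{equation}\label{gapk}
(1+\delta)(q-1)\int_\cy Y_k^{q-2}r_k^2\le(1-2\delta)\|r_k\|_k^2 .
\end{equation}

Assume that \eqref{gapk} fails along a subsequence, and let $\hat r_k:=r_k/\|r_k\|_k$. The weights $\mathsf w_k:=|DY_k|^{p-2}$ are bounded and tend to $1$ a.e. We have $U_k\ge ce^{-C|t|}$ and $m_k'\ge ce^{-C|t|}$. With \eqref{X}, this gives
$$\int_t^{t+1}\mathsf w_k(\tau,\theta)^{-n}\,d\tau\le Ce^{C(p-2)|t|}$$
for $k$ large. We apply the Cauchy--Schwarz inequality to the identity
\begin{equation}\label{rep}
\hat r_k(t,\theta)=-\int_t^\infty e^{a(t-\tau)}(\partial_t\hat r_k-a\hat r_k)(\tau,\theta)\,d\tau ,
\end{equation}
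and get $\int_{\sn}\hat r_k(t,\cdot)^2\le Ce^{C(p-2)|t|}$. By H\"older's inequality, $(\hat r_k)$ is bounded in $W^{1,2n/(n+1)}_{\rm loc}$.

Hence $\hat r_k\to r$ in $L^2(e^{-b|t|})$ for all $b>0$, and $\mathsf w_k^{1/2}D\hat r_k\rightharpoonup Dr$ in $L^2$. The limit satisfies \eqref{rep}, so $r\in H^1(\cy)$. Moreover $r\perp Z$, $\|r\|\le1$ and $(1+\delta)(q_\infty-1)\int U_\infty^{q_\infty-2}r^2\ge1-2\delta$. This contradicts \eqref{gap}.\hfill$\Box$

\begin{claim}\label{c:app}
Let $\Lambda_\infty=\Lambda_{FS}$ and
$$e_k:=(\lambda_k-1)\eps_k^2+\eps_k^4+(p_k-2)\eps_k^{2p_k-1}.$$
There is $c_0>0$ with the following property. For every $\varrho>0$ one can choose $\xi$ so that, for any $y_k\to0$, any $r_k\in W^{1,p_k}(\cy)$ and $k$ large,
$$\Phi_k(Y_k)-\Phi_k(U_k)\ge c_0e_k\qquad\hbox{and}\qquad|\Phi_k'(Y_k)r_k|\le\varrho\,e_k^{1/2}\|r_k\|_k .$$
\end{claim}

\noindent{\it Proof of Claim~\ref{c:app}:} After a rotation, we may assume that the direction $e$ is fixed.

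\smallskip\noindent{\it Step \ref{c:app}.1: the choice of $\xi$.} Here $p=2$, and we drop the index $\infty$. The family $Y$ is smooth in $\eps$, and $Y=U+\eps\phi_1+\eps^2\phi_2+O(\eps^3)$. All terms and their gradients are bounded by multiples of $U$. We have $\phi_1=zU^{q/2}$ and $\phi_2=\phi_2^0+U\xi$, where $\phi_2^0$ is even in $z$ and independent of $\xi$.

The function $\frac12f''(U)\phi_1^2$ is even in $t$ and in $z$, so it is orthogonal to $\mathcal K$. By the Fredholm alternative it equals $\Phi''(U)\phi^*$ for some $\phi^*(t,z)\in H^1(\cy)$, even in $z$. Then
\begin{equation}\label{res2}
\Phi'(Y)=\eps^2\Phi''(U)(\phi_2-\phi^*)+O(\eps^3),\qquad\Phi(Y)=\Phi(U)+C_4\eps^4+o(\eps^4)
\end{equation}
for some number $C_4$. By density, we can choose $\xi$ so that $\varrho':=\|\phi_2-\phi^*\|$ is as small as we wish.

We have $\max_\kappa\Phi(\kappa Y)=\Phi(Y)+O(|\Phi'(Y)Y|^2)$ and ${\rm dist}(Y,\mathcal M)=\eps\|\phi_1\|+O(\eps^2)$. So Theorem~\ref{known}(c) gives $C_4\ge c-C\varrho'^2$, with $c$ and $C$ independent of $\xi$. We take $\varrho'$ so small that $C_4\ge c/2$.

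\smallskip\noindent{\it Step \ref{c:app}.2: the layer.} Let $\nu:=(p-2)/2$ and
$$R:=|X|^p-|X_1|^p-\frac p2|X_1|^{p-2}|X_2|^2,\qquad S:=|X|^{p-2}-|X_1|^{p-2}.$$
With $\tau:=X_1^2/|X|^2$, we have
$$R=|X|^p\,\nu(1+\nu)\int_\tau^1y^{\nu-1}(1-y)\,dy,\qquad0\le S\le\nu|X|^{p-2}\ln(1/\tau).$$
In particular $R\ge0$. On the set where $|z|\le1/2$ and $|t-t_{0,k}|\le c\,\eps_k^{p-1}$, we have $|X_2|\ge c\,\eps_k$ and $\tau\le1/2$. Hence, for $k$ large and with $c$ independent of $\xi$,
\begin{equation}\label{Rlow}
\int_\cy\rho_kR\ge c\,\nu\,\eps_k^{2p-1}.
\end{equation}
Next, $S^2|X|^{4-p}\le C\nu^2(|\sigma_k|+\eps_k)^p\ln^2(1+C\eps_k^2/\sigma_k^2)$. Away from $t_{0,k}$ this is $O(\nu^2\eps_k^4)$. Near $t_{0,k}$ we use the variable $\varsigma=\sigma_k/\eps_k$, for which $dt\le C\eps_k^{p-1}|\varsigma|^{p-2}d\varsigma$. The resulting integrand is $O(|\varsigma|^{2p-6})$ at infinity. Since $p\le9/4$, we obtain
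\begin{equation}\label{Sup}
\int_\cy\rho_kS^2|X|^{4-p}\le C\nu^2\eps_k^{2p-1}.
\end{equation}
We also note that $R\le C|X_2|^p$ and $S|X|\le C|X_2|^{p-1}$.

\smallskip\noindent{\it Step \ref{c:app}.3: the energy.} In $\Phi_k(Y)$ we change variables by $T$, and we write
$$|X|^p=|\sigma_k|^pM^p+\frac p2|\sigma_k|^{p-2}M^{p-2}X_2\cdot X_2+R .$$
Let $\Psi_k(\eps)$ be the value obtained when $R$ is omitted. The functions $\Psi_k$ are even, holomorphic and uniformly bounded on a fixed disc. For $p=2$ we have $R=0$, so $\Psi_k(\eps)\to\Phi_\infty(Y_{\infty,\eps e})$ by dominated convergence. The Taylor coefficients converge too.

For fixed $k$, the omitted term is $o(\eps^2)$ and $\Phi_k$ is of class $C^2$. So \eqref{first} and \eqref{Q} identify the coefficient of $\eps^2$. Therefore
$$\Psi_k(\eps_k)-\Phi_k(U_k)=\frac N2(\lambda_k-1)I_k(\psi_k)\,\eps_k^2+(C_4+o(1))\,\eps_k^4 .$$
Together with \eqref{Rlow}, this is the first inequality of the claim.

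\smallskip\noindent{\it Step \ref{c:app}.4: the derivative.} Let $\tilde r:=r\circ T$. In $\Phi_k'(Y)r$ we change variables by $T$, and we write $|X|^{p-2}=|\sigma_k|^{p-2}M^{p-2}+S$. By \eqref{Sup} and the Cauchy--Schwarz inequality, the term containing $S$ is at most $C\nu^{1/2}e_k^{1/2}\|r\|_k$. The remainder has the form
$$\int_\cy\big(\Gamma_k^0+\eps\Gamma_k^1+\eps^2\Gamma_k^2+O(\eps^3U_k^{p-1})\big)\cdot(\tilde r,\nabla\tilde r),$$
where $|\Gamma_k^i|\le CU_k^{p-1}$ and $\Gamma_k^2\to\Gamma_\infty^2$ a.e.

To identify the first two terms, fix $k$ and a smooth $\tilde r$ with compact support. The term containing $S$ is then $o(\eps)$. By \eqref{first}, the integral of order zero vanishes, and the one of order one equals
$$\Phi_k''(U_k)(zU_k\psi_k,\tilde r)=(\lambda_k-1)\int_\cy U_k^{p-1}W_k\psi_kz\,\tilde r .$$
By density, both identities hold for all $\tilde r\in W^{1,p}(\cy)$. In the same way, \eqref{res2} shows that $\Gamma_\infty^2$ represents $\Phi_\infty''(U_\infty)(\phi_2-\phi^*)$.

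Let $\mathsf v_k:=(U_k|\sigma_k|)^\nu$. Since $\Lambda_\infty>0$, the fields $\mathsf v_k\,(\tilde r_k,\nabla\tilde r_k)/\|r_k\|_k$ are bounded in $L^2$ for $k$ large, by a constant independent of $\xi$. As $1/\mathsf v_k\to1$ in $L^4_{\rm loc}$, every weak limit has the form $(r,\nabla r)$, with $\|r\|\le C$. Moreover $\Gamma_k^2/\mathsf v_k\to\Gamma_\infty^2$ in $L^2$, and $U_k^{p-1}/\mathsf v_k$ is bounded in $L^2$. Collecting terms,
$$|\Phi_k'(Y_k)r_k|\le\Big(C(\lambda_k-1)\eps_k+(C\varrho'+o(1))\,\eps_k^2+o(e_k^{1/2})\Big)\|r_k\|_k ,$$
with $C$ independent of $\xi$. Since $\lambda_k\to1$, the second inequality follows once $C\varrho'<\varrho$.\hfill$\Box$

\medskip\noindent{\bf Proof of Proposition~\ref{p:sym}:} Assume first that $\Lambda_\infty=\Lambda_{FS}$. Choose $\xi$ by Claim~\ref{c:app}, with $\varrho^2<2c_0\delta$. Consider the map which sends $(\kappa,\tau,y)$ to the $L^2$ projection on $Z$ of $\kappa v_k(\cdot+\tau,\cdot)-Y_{k,y}$. It is continuous, and by Claim~\ref{c:conv} it converges uniformly near $(1,0,0)$.

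The limit map vanishes at $(1,0,0)$. Its differential there is invertible, being a Gram matrix of a basis of $\rr U_\infty\oplus\mathcal K$. By degree theory, there are $(\kappa_k,\tau_k,y_k)\to(1,0,0)$ such that
$$\kappa_kv_k(\cdot+\tau_k,\cdot)=Y_k+r_k,\qquad r_k\perp Z,\qquad\|r_k\|_\infty\to0 .$$
Since $v_k$ is a ground state, $\Phi_k(\kappa_kv_k)\le\Phi_k(v_k)\le\Phi_k(U_k)$. By Claims~\ref{c:coer} and~\ref{c:app},
$$0\ge c_0e_k-\varrho\,e_k^{1/2}\|r_k\|_k+\frac\delta2\|r_k\|_k^2 .$$
Hence $y_k=0$ and $r_k=0$, and $v_k$ is radial.

If $\Lambda_\infty<\Lambda_{FS}$, we argue in the same way without the variable $y$. Then $Y_k=U_k$, and Claim~\ref{c:coer} alone gives $r_k=0$.\hfill$\Box$

\medskip\noindent{\bf Proof of Theorem~\ref{th2}:} Let $p\ge2$ and $\lambda<1$. By truncating the derivative of a minimizer and cutting off, we find a Lipschitz $\psi$ with compact support and $E(\psi)<I(\psi)$. Since $p\ge2$, we have $A(\eps z\psi)=\frac N2\eps^2E(\psi)+o(\eps^2)$. Claim~\ref{c:exp} gives $c_\mu<\Phi(U)$, so no extremal is radial.

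For $\lambda\ge1$, symmetry follows from Theorem~\ref{known}(b) if $p=2$, and from Proposition~\ref{p:sym} if $p>2$ is close to $2$. Claim~\ref{c:rad} identifies the extremals. The value of the constant follows from \eqref{ode} and from $c_\mu=(\frac1p-\frac1q)K(n,p,\mu,s)^{-q/(q-p)}$.\hfill$\Box$

\section{Appendix: The case $p\le7/6$}

Let $n=3$, $1<p\le7/6$, $J=1$ and $c_1=1$. By Section~\ref{s:th1}, it remains to prove point (i) of Theorem~\ref{th1} for $s$ small. We argue by contradiction. In view of \eqref{lam0}, there are $s_k\to0$ and $\Lambda_k>0$ such that $U_k$ is a ground state and $\lambda_k\le1$.

The bounds in Claim~\ref{c:large} are uniform as $s\to0$, so we may assume that $\Lambda_k$ converges. Then $U_k\to U$, the radial solution of the limit problem with $s=0$. Let $u_k$ and $u$ be the corresponding functions on $\rr^3$, and let $p^\star:=p^\star(0)$. Define
$$\mathcal A(y):=\int_{\rr^3}\frac{u^p}{|x+y|^p}\,dx,\qquad\mathcal B(y):=\int_{\rr^3}u^{p^\star}\ln|x+y|\,dx .$$

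\begin{claim}\label{c:min}
Along a subsequence, $\Lambda_k/s_k\to\kappa\in[0,\infty)$. The function $\mathcal G:=\kappa\mathcal A+\frac p{p^\star}\mathcal B$ has a minimum at $0$, and $\Delta\mathcal G(0)\le0$.
\end{claim}

\noindent{\it Proof of Claim~\ref{c:min}:} We compare the extremal $u_k$ with its translate $u_k(\cdot-y)$ in \eqref{hs}. The gradient term does not change. Expanding $|x+y|^{-s_k}$ in $s_k$, we get
$$\Lambda_k\big(\mathcal A(0)-\mathcal A(y)+o(1)\big)\le\frac p{p^\star}\,s_k\big(\mathcal B(y)-\mathcal B(0)+o(1)\big).$$
Since $\mathcal A(y)\to0$ at infinity, $\Lambda_k=O(s_k)$. Dividing by $s_k$, we see that $\mathcal G\ge\mathcal G(0)$. Also $\Lambda_k\to0$, so $u$ is a multiple of a dilation of $(1+|x|^{p'})^{-a}$.

Let $\psi_k$ be as in Claim~\ref{c:lsc}. It vanishes at $t_{0,k}$, so its restrictions to the two sides of $t_{0,k}$ are minimizers or zero. By \eqref{pic} with $\zeta=a-\sigma_k$, and since $\lambda_k\le1$, the left one is zero. We multiply the second identity of \eqref{sols} by $\psi_k$ and integrate over $(t_{0,k},\infty)$. By Claim~\ref{c:psi} there are no boundary terms, and so
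\begin{equation}\label{pair}
\int_\rr\rho_ke^{-t}\big(s_kU_k^{q_k-p}-p\Lambda_k\big)\psi_k=(\lambda_k-1)\int_\rr\rho_kW_k\sigma_ke^{-t}\psi_k\le0 .
\end{equation}

By Claim~\ref{c:lsc} and \eqref{pic}, $\psi_k$ converges boundedly to a positive multiple of $\sigma e^{-t}=-\partial_{|x|}u/u$. Since $pa=3-p>1$, we have $\rho_ke^{-t}\le Ce^{-c|t|}$. So we can divide \eqref{pair} by $s_k$ and pass to the limit. One integration by parts gives
$$\Delta\mathcal A(0)=-p^2\int_\cy U^p\sigma e^{-2t},\qquad\Delta\mathcal B(0)=p^\star\int_\cy U^{p^\star}\sigma e^{-2t}.$$
The limit of \eqref{pair} is therefore $\Delta\mathcal G(0)\le0$.\hfill$\Box$

\medskip\noindent{\bf Proof of Theorem~\ref{th1} when $p\le7/6$:} Since $p'\ge7$, the radial function $\mathcal G$ is of class $C^4$, and $u-u(0)=O(|x|^7)$ at the origin. In $\rr^3\setminus\{0\}$,
$$\Delta^2|x|^{-p}=(p-1)p(p+1)(p+2)|x|^{-p-4}>0,\qquad\Delta^2\ln|x|=2|x|^{-4}>0 .$$
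We integrate by parts and use $u<u(0)$ in $\rr^3\setminus\{0\}$. This gives
$$\Delta^2\mathcal G(0)=\kappa\int_{\rr^3}\big(u^p-u(0)^p\big)\Delta^2|x|^{-p}\,dx+\frac p{p^\star}\int_{\rr^3}\big(u^{p^\star}-u(0)^{p^\star}\big)\Delta^2\ln|x|\,dx<0 .$$
A radial $C^4$ function with $\Delta\mathcal G(0)\le0$ and $\Delta^2\mathcal G(0)<0$ cannot have a minimum at $0$. This contradicts Claim~\ref{c:min}, and the proof of Theorem~\ref{th1} is complete.\hfill$\Box$

\end{document}
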